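\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath}

\title{Improving the Weil and Oesterl\'e Bounds by a Constant Factor\\
outside the Hermitian, Suzuki and Ree Cases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\ord{\operatorname{ord}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{exa}{Example}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
Let $N_q(g)$ be the largest number of rational points on a curve of genus
$g$ over $\F_q$. We prove that for every $\varepsilon>0$ there is a
$\delta>0$ such that $N_q(g)\le(2-\delta)g\sqrt q$ for all large
non-square $q$ and all $g\ge q^{1/2+\varepsilon}$. The constant $2$ in
Weil's bound had been lowered for arbitrary curves only when $g$ is at
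least of the order of $q$.

More generally, for $g$ well between $q^{(h-2)/2}$ and $q^{(h-1)/2}$ the
explicit formulae give the bound $(1+o(1))g\sqrt q/\cos(\pi/h)$. We lower
this by a constant factor unless $2\cos(\pi/h)\sqrt q$ is an integer. The
exceptions are exactly the three cases in which the Hermitian, Suzuki and
Ree curves attain the bound. The proof uses auxiliary sections on a large
power of the curve, and a zero estimate in characteristic $p$.
\end{abstract}

\section{Introduction}

A curve of genus $g$ over $\F_q$ with $N$ rational points satisfies Weil's
inequality
\begin{center}
(W) \hspace{20pt} $N\le q+1+2g\sqrt q$.
\end{center}
The last term dominates once $g$ is large compared to $\sqrt q$, and the
first question is then the size of $N/(g\sqrt q)$. Ihara \cite{Ih} showed
that the constant $2$ can be lowered when $g>(q-\sqrt q)/2$. Serre's
explicit formulae, in the optimal form due to Oesterl\'e
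\cite[Ch.~V, VI]{Se2}, lower it further as $g$ grows (see also \cite{HP}).
For large $q$ these bounds form a staircase. Fix $h\ge3$, and let
$q\to\infty$ with $g/q^{(h-2)/2}\to\infty$ and $g/q^{(h-1)/2}\to0$. The best
of them is then
\begin{center}
(O) \hspace{20pt}
$\displaystyle N\le\Bigl(\frac1{\cos(\pi/h)}+o(1)\Bigr)g\sqrt q$.
\end{center}
The step $h=3$ is Weil's bound and the step $h=4$ is Ihara's. As
$h\to\infty$ the constants tend to $1$, in agreement with the
Drinfeld--Vl\u adu\c t bound \cite{VD}.

These bounds use only the zeta function, and much work has gone into
improving them by arithmetic and geometry. Serre \cite{Se} replaced
$2\sqrt q$ by its integer part. Fuhrmann and Torres \cite{FT} excluded
equality in (W) for a range of genera. Lauter \cite{La} used Galois
descent, Honda--Tate theory and the indecomposability of Jacobians to lower
the bounds in many cases, notably for $q=2^3,2^5,2^{13},3^3,3^5,5^3,5^7$,
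and suggested that geometric methods should give much more. Howe and Lauter
\cite{HL,HL2} developed this approach, and Hallouin, Moustrou and Perret
\cite{HMP} recently extended Serre's refinement to Ihara's bound. None of
these results changes the constant in (O). Larger savings are known for
special curves, such as hyperelliptic curves over prime fields
\cite{Ko,Stark} and curves with a suitable embedding of small degree
\cite{SV}.

In this paper we determine exactly when the constant in (O) can be lowered
for all $g\ge q^{(h-2)/2+\varepsilon}$. It can, unless
$2\cos(\pi/h)\sqrt q\in\Z$ (Theorem \ref{main}). In particular (W) can be
improved by a constant factor over every large non-square field as soon as
$g\ge q^{1/2+\varepsilon}$. In large characteristic the constants are
explicit. For example, over a prime field we show that
$$N\le 2\sqrt{1-1/m}\;g\sqrt p+10\,p\,g^{1/m}+6m^3g$$
for every integer $m\ge2$ (Theorem \ref{explicit}). The results concern
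large $q$. They do not affect the tables for small fields, and they do not
improve the Drinfeld--Vl\u adu\c t bound.

The method of Stepanov \cite{Step}, Bombieri \cite{Bo} and St\"ohr--Voloch
\cite{SV} amounts to taking a section on $C\times C$ which vanishes to high
order on the diagonal, and restricting it to the graph of Frobenius. We
work on $C^m$ with $m$ large, and use weighted orders of vanishing as in
Roth's theorem \cite{Ro}. Passing to $m$ variables lowers the genus at
which the method takes effect. The price is a zero estimate, which plays
the part of Dyson's lemma \cite{Dy,EV}, and whose strength depends on the
digits of $2\cos(\pi/h)\sqrt q$ in base $p$.

Section \ref{exceptional} states the main theorem. In Section \ref{powers}
we attach to a curve with many points a form in $m$ variables with $m+1$
very singular points. Section \ref{frobenius} proves the zero estimate
which limits such forms, using rational functions that are constructed in
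Section \ref{pade}. The bounds are deduced in Section \ref{bounds}.

\section{Exceptional Pairs}
\label{exceptional}

\noindent
NOTATION. Throughout, $q$ is a power of the prime $p$, and $\Bbbk$ is an
algebraic closure of $\F_q$. The letter $C$ denotes a smooth, projective,
geometrically irreducible curve over $\F_q$ of genus $g\ge2$, and
$N=\#C(\F_q)$. The maximum of $N$ for given $q$ and $g$ is $N_q(g)$. The
integer $m\ge2$ is a number of variables, and we put
$$\kappa=2g-2,\qquad T=8g^{1/m}.$$

\noindent
{\bf Definition } For an integer $h\ge3$, the pair $(q,h)$ is
{\it exceptional} if $2\cos(\pi/h)\sqrt q$ is an integer.
\vspace{10pt}

The number $2\cos(\pi/h)\sqrt q$ is an algebraic integer, so it is
irrational when $(q,h)$ is not exceptional. When $(q,h)$ is exceptional,
$4\cos^2(\pi/h)$ is a rational algebraic integer, hence equal to $1$, $2$
or $3$. The exceptional pairs are therefore those of Table 1. For large $q$
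each of them comes with a Deligne--Lusztig curve \cite{Han}.

\begin{table}[h]
\begin{center}
\caption{The exceptional pairs}
\vspace{4pt}
\begin{tabular}{|c|c|c|c|c|}
\hline
$h$ & $q$ & curve & $g$ & $N$\\
\hline
$3$ & $q_0^2$ & Hermitian & $q_0(q_0-1)/2$ & $q^{3/2}+1$\\
$4$ & $2q_0^2$ & Suzuki & $q_0(q-1)$ & $q^2+1$\\
$6$ & $3q_0^2$ & Ree & $3q_0(q-1)(q+q_0+1)/2$ & $q^3+1$\\
\hline
\end{tabular}
\end{center}
\end{table}

\begin{thm}\label{main}
Let $h\ge3$ and $\varepsilon>0$. There are constants $\delta>0$ and $M$,
depending only on $h$ and $\varepsilon$, such that
$$N_q(g)\le\Bigl(\frac1{\cos(\pi/h)}-\delta\Bigr)g\sqrt q$$
whenever $q\ge M$, the pair $(q,h)$ is not exceptional, and
$g\ge q^{(h-2)/2+\varepsilon}$.
\end{thm}

\begin{rem}
{\rm None of the three exceptions can be removed if $\varepsilon<1/2$. As
$q\to\infty$, the curves in Table 1 satisfy
$g\sim\cos(\pi/h)\,q^{(h-1)/2}$ and $N\sim g\sqrt q/\cos(\pi/h)$. In this
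respect the statement resembles the Feit--Higman theorem on generalized
polygons \cite{FH}.}
\end{rem}

\begin{rem}
{\rm In \cite{La} the {\it defect} of $C$ is $q+1+g[2\sqrt q]-N$. By the
case $h=3$, every curve of genus $g\ge q^{1/2+\varepsilon}$ over a large
non-square field has defect at least a constant times $g\sqrt q$. This
includes the large odd powers of a fixed prime.}
\end{rem}

\section{Powers of the Curve}
\label{powers}

Write $\partial^\alpha$ for the Hasse derivative of multi-order
$\alpha=(\alpha_1,\dots,\alpha_m)$. Let $O=(1,\dots,1)\in\Bbbk^m$, and let
$P_b$ be the point obtained from $O$ by changing the $b$-th coordinate to
$0$. For a non-zero form $H\in\Bbbk[x_1,\dots,x_m]$ and a real $\rho>0$, set
\begin{align*}
v_0(H)&=\min\{\,|\alpha| : \partial^\alpha H(O)\ne0\,\},\\
v_{b,\rho}(H)&=\min\{\,\rho\alpha_b+\textstyle\sum_{c\ne b}\alpha_c :
\partial^\alpha H(P_b)\ne0\,\}.
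\end{align*}
Note that $v_{b,\rho}(H)$ is non-decreasing in $\rho$.

\begin{prop}\label{global}
Let $K\ge1$. Let $w_1,\dots,w_K$ be positive real numbers, put $w_0=1$ and
$w_{K+1}=0$, and suppose that
\begin{equation}\label{weights}
N(w_{l-1}+qw_{l+1})\ge\kappa qw_l\qquad(1\le l\le K).
\end{equation}
Then there are an integer $i\ge1$, a real $\eta\ge0$, and a non-zero form
$H$ in $m$ variables, of some degree $n$, such that
$$v_0(H)\ge i,\qquad v_{b,1/w_1}(H)\ge i-\eta\quad(1\le b\le m),$$
$$N(n-i)\le(\kappa+T)\,i,\qquad
Nmw_1\eta\le i\sum_{l=1}^Kw_l\bigl(q^lT+m(\kappa+T)\bigr).$$
\end{prop}

\noindent
Proof: By (\ref{weights}) we have $N>0$. The form $H$ will be the initial
form, at a rational point, of a section of a line bundle on $C^m$.

\vspace{6pt}\noindent
{\it Step 1: the section.} Let $L$ be a line bundle on $C$, defined over
$\F_q$, of large degree $D$. The bundle $L^{\boxtimes m}$ on $C^m$ has
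$(D+1-g)^m$ independent sections. Let $\mathcal I$ be the ideal of the small
diagonal. Its conormal bundle is $\Omega_C^{\oplus(m-1)}$, so
$L^{\boxtimes m}\otimes\mathcal I^r/\mathcal I^{r+1}$ is a sum of
$\binom{r+m-2}{m-2}$ line bundles on $C$ of degree $mD+\kappa r$. Put
$i_0=\lceil mD/T\rceil$. Vanishing to order $i_0$ along the diagonal
imposes at most
$$\binom{i_0+m-2}{m-1}(mD+\kappa i_0)$$
linear conditions. As $D\to\infty$, this number divided by $D^m$ tends to
$$\frac{m^{m-1}}{(m-1)!}\cdot\frac{m(1+\kappa/T)}{T^{m-1}}
\le\frac{5m}4\Bigl(\frac38\Bigr)^{m-1}<1.$$
Here we used $m^{m-1}/(m-1)!\le3^{m-1}$ and
$1+\kappa/T\le\frac54g^{1-1/m}$. So for large $D$ there is a non-zero section
$f$, defined over $\F_q$, which vanishes to order at least $i_0$ along the
diagonal.

\vspace{6pt}\noindent
{\it Step 2: leading coefficients.} Let $F:C\to C$ be the $q$-Frobenius
morphism. Fix an index $b$; to simplify the notation take $b=1$. For
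$0\le l\le K$ define
$$\gamma_l:C\to C^m,\qquad\gamma_l(x)=(F^lx,x,\dots,x).$$
Choose an open set $U\subset C$ with an \'etale coordinate and a
trivialization of $L$, all defined over $\F_q$. Then $f$ and its derivatives
are functions on $U^m$. Let $\Sigma_l$ be the set of $\alpha$ with
$\gamma_l^*\partial^\alpha f\ne0$. It is non-empty because $f\ne0$.

Write $\alpha=(j,\beta)$ with $j=\alpha_1$. A change of coordinate and
trivialization multiplies $\partial^\alpha f$ by the transition function of
$\boxtimes_c(L\otimes\Omega_C^{\alpha_c})$, and adds a combination of the
$\partial^{\alpha'}f$ with $\alpha'<\alpha$ in the product order. Hence the
minimal elements of $\Sigma_l$ do not depend on the choices. Moreover, for a
minimal $\alpha$ the functions $\gamma_l^*\partial^\alpha f$ glue to a non-zero
global section of a line bundle on $C$ of degree
\begin{equation}\label{degree}
q^l(D+\kappa j)+(m-1)D+\kappa|\beta|.
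\end{equation}
Put
$$\nu_l=\min\{\,j/w_l+|\beta| : (j,\beta)\in\Sigma_l\,\}.$$
The minimum is attained only at minimal elements of $\Sigma_l$, so $\nu_l$
does not depend on the choices either. Put $i=\nu_0$. This number is
independent of $b$, and $i\ge i_0$, so that
\begin{equation}\label{large}
mD\le Ti.
\end{equation}

\vspace{6pt}\noindent
{\it Step 3: comparison of the $\nu_l$.} Set $\bar\nu_l=\min(\nu_l,i)$ for
$0\le l\le K$, and
$$J_l=q^{l-1}w_{l-1}w_l(\bar\nu_{l-1}-\bar\nu_l)\quad(1\le l\le K),\qquad
J_{K+1}=0.$$
We claim that
\begin{equation}\label{flux}
N(J_l-J_{l+1})\le w_l\bigl((q^l+m)D+\kappa i\bigr)\qquad(1\le l\le K).
\end{equation}
If $\nu_l\ge i$, then $J_l\le0\le J_{l+1}$ and there is nothing to prove.
Suppose that $\nu_l<i$. Let $\alpha=(j,\beta)$ attain $\nu_l$, and put
$r=|\beta|$. Then $r\le\nu_l=\bar\nu_l<i$ and $j=w_l(\nu_l-r)$.

Let $P\in C(\F_q)$, and use as coordinate a uniformizer $z$ at $P$. At
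$(P,\dots,P)$ the section $f$ becomes an element of
$\F_q[[x_1,\dots,x_m]]$, and $\gamma_l$ is given by
$z\mapsto(z^{q^l},z,\dots,z)$. Consider
$$G(x,z)=(\partial^{(0,\beta)}f)(x,z,\dots,z)\in\F_q[[x,z]].$$
For $0\le t\le K$ put $j_t=\max(0,\lceil w_t(\nu_t-r)\rceil)$, so that
$j_l=j$. By the definition of $\nu_t$, the derivatives of $G$ in $x$ of
order less than $j_t$ vanish at $x=z^{q^t}$. The elements $x-z^{q^t}$ are
non-associate primes, so $G$ is divisible by
$\prod_t(x-z^{q^t})^{j_t}$. It follows that
$$\gamma_l^*\partial^\alpha f=(\partial_x^{\,j}G)(z^{q^l},z)$$
is divisible by $\prod_{t\ne l}(z^{q^l}-z^{q^t})^{j_t}$. Its order at $P$ is
thus at least $q^{l-1}j_{l-1}+q^lj_{l+1}$. Here and in the next formula,
the term of index $l+1$ is absent if $l=K$. We sum over $P$ and compare with
(\ref{degree}):
\begin{multline*}
N\bigl(q^{l-1}w_{l-1}(\bar\nu_{l-1}-r)+q^lw_{l+1}(\bar\nu_{l+1}-r)\bigr)\\
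\le\kappa q^lw_l(\bar\nu_l-r)+(q^l+m)D+\kappa i.
\end{multline*}
By (\ref{weights}), the first term on the right is at most
$N(q^{l-1}w_{l-1}+q^lw_{l+1})(\bar\nu_l-r)$. Moving this to the left and
multiplying by $w_l$ gives (\ref{flux}).

Now add the inequalities (\ref{flux}). Since $J_1=w_1(i-\bar\nu_1)$, we get
$\nu_1\ge i-\eta$, where $\eta$ is defined by
$$Nw_1\eta=\sum_{l=1}^Kw_l\bigl((q^l+m)D+\kappa i\bigr).$$
This holds for each choice of the index $b$. The stated bound for $\eta$
follows from (\ref{large}).

\vspace{6pt}\noindent
{\it Step 4: the initial form.} Take $\alpha\in\Sigma_0$ with $|\alpha|=i$.
By (\ref{degree}) there is a point $P\in C(\F_q)$ at which
$\gamma_0^*\partial^\alpha f$ has order at most $(mD+\kappa i)/N$. Expand $f$
at $(P,\dots,P)$ as above. Let $H$ be the non-zero homogeneous part of least
degree, and let $n$ be that degree. The order of
$\gamma_0^*\partial^\alpha f$ at $P$ is at least $n-i$, so
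$$N(n-i)\le mD+\kappa i\le(\kappa+T)i.$$
Finally, for any $\alpha$, the coefficient of $z^{n-|\alpha|}$ in
$\gamma_0^*\partial^\alpha f$ is $\partial^\alpha H(O)$, and in
$\gamma_1^*\partial^\alpha f$ it is $\partial^\alpha H(P_b)$. Hence
$v_0(H)\ge i$ and $v_{b,1/w_1}(H)\ge\nu_1\ge i-\eta$. $\square$

\section{Frobenius Equations}
\label{frobenius}

We bound the degree of $H$ from below by restricting $H$ to a curve through
a general point. The curve is cut out by equations involving a power of the
absolute Frobenius, and the following rational functions.

Let $0\le e\le k<\ell$ be integers, with $k\ge1$. Let $\mathcal W(k,\ell,e)$
be the $\Bbbk$-vector space of all $W=(W_1,\dots,W_m)$, with
$W_a\in\Bbbk(x_1,\dots,x_m)$, such that
\begin{itemize}
\item each $x_a^kW_a$ is a form of degree $k-e$;
\item each difference $W_a-W_b$ vanishes at $O$ to order at least $\ell-e$.
\end{itemize}

\noindent
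{\bf Definition } The pair $(k,\ell)$ is {\it admissible} (for the given $m$
and $p$) if, for some $e$ and some $\xi\in(\Bbbk^*)^m$, evaluation at $\xi$
maps $\mathcal W(k,\ell,e)$ onto $\Bbbk^m$.
\vspace{10pt}

The points $\xi$ with this property then form a dense open set.

\begin{prop}\label{local}
Let $(k,\ell)$ be admissible, let $Q>\ell$ be a power of $p$, and put
$\rho=Q/k$. Let $i,\eta\ge0$, and let $H$ be a non-zero form of degree $n$
with $v_0(H)\ge i$ and $v_{b,\rho}(H)\ge i-\eta$ for all $b$. Then
$$n-i+\frac{m\eta}\rho\ \ge\ \frac\ell Q\Bigl(1-\frac{m^3}\rho\Bigr)\,i.$$
\end{prop}

\noindent
Proof: Choose $\xi$ as in the definition, with distinct coordinates and with
$H(\xi)\ne0$. Choose $W\in\mathcal W(k,\ell,e)$ with $W_a(\xi)=\xi_a^Q$ for all
$a$. The $m-2$ homogeneous equations
$$(x_a-x_m)^Q(W_1-W_m)=(x_1-x_m)^Q(W_a-W_m)\qquad(2\le a\le m-1)$$
hold at $\xi$. They therefore hold on some irreducible curve in $\P^{m-1}$
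through $\xi$. Let $d$ be the degree of this curve, and let $B$ be its
normalization. None of $H$, $x_a$, $x_a-x_b$, $W_a-W_b$ $(a\ne b)$ vanishes
identically on $B$. Since raising to the $Q$-th power is additive, the
quotient
\begin{equation}\label{phi}
\phi=\frac{(x_a-x_b)^Q}{W_a-W_b}
\end{equation}
is the same on $B$ for all $a\ne b$. It is a non-zero rational section of
$\mathcal O(Q+e)$.

Let $t\in B$ be a zero of $\phi$, of order $u_t>0$. Scale the coordinates so
that all are regular at $t$ and one of them, $x_c$, is equal to $1$. Let $I_t$
be the set of indices $a$ with $x_a(t)=0$. If $a\in I_t$, then $x_a-x_c$ is a
unit, and $W_a-W_c$ has a pole of order at most $k\ord_tx_a$. If
$a\notin I_t$, then $W_a-W_c$ is regular. So (\ref{phi}) gives
\begin{equation}\label{contact}
\ord_tx_a\ge\frac{u_t}k=\frac{\rho u_t}Q\quad(a\in I_t),\qquad
\ord_t(x_a-1)\ge\frac{u_t}Q\quad(a\notin I_t).
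\end{equation}
We say that $t$ has type $0$, $1$ or $2$ according as $I_t$ has no element,
one element, or more.

If $t$ has type $0$, it lies over $O$. Put $\omega=\min_a\ord_t(x_a-1)$ and
$\lambda=\ell-e$. Then $\ord_tH\ge i\omega$. Applying (\ref{phi}) to $c$ and
an index attaining $\omega$, we find $u_t\le(Q-\lambda)\omega$. Thus
$$\ord_tH\ge\frac{iu_t}{Q-\lambda}\qquad\mbox{(type $0$)}.$$
If $I_t=\{b\}$, we expand $H$ at $P_b$ and use (\ref{contact}), obtaining
$$\ord_tH\ge\frac{(i-\eta)u_t}Q\qquad\mbox{(type $1$)}.$$

Let $dU_j$ be the sum of the $u_t$ over the zeros of type $j$. The degree of
$\phi$ gives $U_0+U_1+U_2\ge Q+e$. Each $x_a$ has $d$ zeros, so
(\ref{contact}) gives
$$U_1+U_2\le mk,\qquad\mbox{and hence}\qquad U_0/Q\ge1-m/\rho.$$
Next we show that $U_2$ is small. For $a\ne b$, the section $x_a-x_b$ has $d$
zeros. By (\ref{contact}), at least $dU_0/Q$ of them lie at points of type
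$0$, which leaves at most $dm/\rho$. At a point with $a,b\in I_t$ we have
$\ord_t(x_a-x_b)\ge u_t/k$. Summing over the pairs $\{a,b\}$, we get
$$U_2\le\binom m2\frac{km}\rho.$$

Now $H$ has $nd$ zeros on $B$. Using $Q/(Q-\lambda)\ge1+\lambda/Q$, we find
\begin{align*}
Qn&\ge i(1+\lambda/Q)U_0+(i-\eta)U_1\\
&\ge i(Q+e-U_2)+i\lambda(1-m/\rho)-mk\eta.
\end{align*}
Since $e+\lambda=\ell$, and $k,\lambda\le\ell$, and $m+m\binom m2\le m^3$,
it follows that
$$Q(n-i)+mk\eta\ge i\ell\,(1-m^3/\rho).$$
Dividing by $Q$ gives the result. $\square$

\section{Pad\'e Approximation}
\label{pade}

Proposition \ref{local} is stronger the larger $\ell/k$ is. We now construct
the admissible pairs that we need. The integrals in part (a) are modelled
on those of Hermite \cite{He}.

\begin{prop}\label{pairs}
Let $k\ge1$.

{\rm (a)} If $k<\ell\le mk/(m-1)$ and $\ell\le p$, then $(k,\ell)$ is
admissible.

{\rm (b)} Under the same hypotheses, $(p+k,p+\ell)$ is admissible.

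{\rm (c)} If at least $m$ of the binomial coefficients $\binom kj$,
$0\le j\le k$, are prime to $p$, then $(k,k+1)$ is admissible.
\end{prop}

\noindent
Proof: Two observations are used in (a) and (c). First, the constant vector
$(1,\dots,1)$ lies in $\mathcal W(k,\ell,0)$. Second, if $\xi$ has distinct
coordinates, then a linear form $y$ with $y(O)=1$ can be given any value at
$\xi$.

\vspace{6pt}
(a) Put $r=\ell-k-1\ge0$ and $s=k-1-(m-1)r$. The hypothesis gives
$s\ge m-2$, and we have $mr+s=\ell-2$. Let $y_1,\dots,y_s$ be linear forms
with $y_j(O)=1$. Since $\ell\le p$, there is a unique polynomial
$\Phi(\zeta)$ of degree less than $p$ with
$$\Phi(0)=0,\qquad
\Phi'(\zeta)=\prod_{b=1}^m(1-x_b\zeta)^r\prod_{j=1}^s(1-y_j\zeta).$$
Set $W_a=(x_1-x_2)\Phi(1/x_a)$. The integrals below are formal integrals of
polynomials of degree at most $p-2$. We have
$$x_a^k\,\Phi(1/x_a)=\int_0^1(1-v)^r\prod_{b\ne a}(x_a-x_bv)^r
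\prod_{j=1}^s(x_a-y_jv)\,dv,$$
which is a form of degree $k-1$. Also
$$\Phi(1/x_a)-\Phi(1/x_b)=\Bigl(\frac1{x_a}-\frac1{x_b}\Bigr)
\int_0^1\Phi'\Bigl(\frac v{x_a}+\frac{1-v}{x_b}\Bigr)dv.$$
Each of the $\ell-2$ factors of this integrand vanishes at $O$, identically
in $v$. So the left side vanishes at $O$ to order at least $\ell-1$. Hence
$W\in\mathcal W(k,\ell,0)$.

Let $\xi\in(\Bbbk^*)^m$ have distinct coordinates. Consider the polynomials
$\Psi\in\Bbbk[\zeta]$ of degree at most $mr+m-1$ whose derivative is divisible
by $\prod_b(1-\xi_b\zeta)^r$. As $mr+m-1\le\ell-1<p$, they form a space of
dimension $m$. The products $\prod_j(1-y_j(\xi)\zeta)$ span the polynomials
of degree at most $s$, and $s\ge m-2$. So the image of evaluation at $\xi$
contains the vector $(\Psi(1/\xi_a))_a$ for each such $\Psi$. If this vector
is zero, then $\Psi$ has $m$ zeros of multiplicity at least $r+1$, and so
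$\Psi=0$. The image therefore has dimension $m$.

\vspace{6pt}
(b) For $W\in\mathcal W(k,\ell,0)$ we have
$$x_a^{-p}W_a-x_b^{-p}W_b=x_a^{-p}(W_a-W_b)+(x_a^{-1}-x_b^{-1})^pW_b.$$
This vanishes at $O$ to order at least $\min(\ell,p)=\ell$. Hence
$(x_a^{-p}W_a)_a$ lies in $\mathcal W(p+k,p+\ell,p)$, and the claim follows
from the proof of (a).

\vspace{6pt}
(c) For a linear form $y$ with $y(O)=1$, set
$$W_a=\frac{x_1-x_2}y\Bigl(1-\bigl(1-y/x_a\bigr)^k\Bigr).$$
Then $W\in\mathcal W(k,k+1,0)$. If $\xi\in(\Bbbk^*)^m$ has distinct
coordinates, the image of evaluation at $\xi$ thus contains
$((1-t/\xi_a)^k)_a$ for every $t\in\Bbbk^*$. So it contains $(\xi_a^{-j})_a$
whenever $p\nmid\binom kj$. For $m$ distinct exponents $j$, the determinant of
these vectors is a non-zero polynomial in the $1/\xi_a$. $\square$

\begin{rem}
{\rm The role of the digits of $k$ in (c) is reminiscent of Han's theorem
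on the syzygies of powers of three linear forms (see \cite{Mo}). We do not
use that theorem.}
\end{rem}

\section{Upper Bounds}
\label{bounds}

We first combine Propositions \ref{global} and \ref{local}.

\begin{lem}\label{basic}
Suppose that $w_0,\dots,w_{K+1}$ are as in Proposition \ref{global}. Let
$(k,\ell)$ be admissible, and let $Q>\ell$ be a power of $p$ with
$k/Q\le w_1$. Then
$$N\,\frac\ell Q\,(1-m^3w_1)\le\kappa+T+
\sum_{l=1}^Kw_l\bigl(q^lT+m(\kappa+T)\bigr).$$
\end{lem}

\noindent
Proof: Since $\rho=Q/k\ge1/w_1$, Proposition \ref{local} applies to the form
given by Proposition \ref{global}. It yields
$(\ell/Q)(1-m^3w_1)\,i\le n-i+mw_1\eta$. Now multiply by $N/i$. $\square$

\vspace{10pt}
For $h\ge3$ and $0<\theta\le\pi/h$, put
$$R(\theta)=\frac{\sin((h-2)\theta)}{\sin((h-1)\theta)}
=2\cos\theta-\frac{\sin h\theta}{\sin((h-1)\theta)}.$$
In particular $R(\pi/h)=2\cos(\pi/h)$.

\begin{lem}\label{asymptotic}
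Fix $h\ge3$, $m\ge2$, $0<\theta<\pi/h$ and $\mu>0$. There is a constant $M$
with the following property. Suppose that $q\ge M$ and
$g^{1-1/m}\ge Mq^{(h-2)/2}$. Suppose also that there are an admissible pair
$(k,\ell)$ and a power $Q$ of $p$ such that, with $\sigma=\sqrt q/Q$,
$$k\sigma\le R(\theta),\qquad2\cos\theta+\mu\le\ell\sigma\le4.$$
Then $N_q(g)<g\sqrt q/\cos\theta$.
\end{lem}

\noindent
Proof: Suppose that $N\ge g\sqrt q/\cos\theta$. Take $K=h-2$ and
$$w_l=q^{-l/2}\,\frac{\sin((h-1-l)\theta)}{\sin((h-1)\theta)}
\qquad(0\le l\le K+1).$$
Then $w_{l-1}+qw_{l+1}=2\sqrt q\,w_l\cos\theta$, so (\ref{weights}) holds. We
have $k/Q\le R(\theta)/\sqrt q=w_1$, and $\ell<Q$ if $q>16$. Apply Lemma
\ref{basic} and divide by $g$. The result is
$$(2+\mu)\bigl(1-O(q^{-1/2})\bigr)\le
2+O\bigl(q^{-1/2}+q^{(h-2)/2}g^{1/m-1}\bigr),$$
with constants depending only on $h$, $m$ and $\theta$. This is false when
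$M$ is large. $\square$

\subsection{Arbitrary characteristic}

\noindent
Proof of Theorem \ref{main}: Fix $m$ so large that
$$\Bigl(1-\frac1m\Bigr)\Bigl(\frac{h-2}2+\varepsilon\Bigr)>\frac{h-2}2.$$
The hypothesis on $g$ in Lemma \ref{asymptotic} then holds for large $q$. Put
$c=2\cos(\pi/h)$, so that $1\le c<2$.

We claim that there is a $\mu>0$, depending only on $h$ and $m$, with the
following property. Whenever $(q,h)$ is not exceptional, there are an
admissible pair $(k,\ell)$ and a power $Q$ of $p$ such that
\begin{equation}\label{straddle}
k\sigma\le c-\mu,\qquad c+2\mu\le\ell\sigma\le4\qquad(\sigma=\sqrt q/Q).
\end{equation}
Granting this, choose $\theta<\pi/h$ so close to $\pi/h$ that
$R(\theta)\ge c-\mu$ and $2\cos\theta\le c+\mu$. Lemma \ref{asymptotic} then
gives the theorem, with $\delta=1/\cos(\pi/h)-1/\cos\theta$.

The inequalities (\ref{straddle}) persist when $\mu$ is decreased. So it is
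enough to prove the claim separately in each of three cases.

\begin{itemize}
\item {\it $q$ is not a square and $p$ is large.} Fix $0<\mu<1/2$ with
$c+2\mu<\frac m{m-1}(c-\mu)$. Take $Q=\sqrt{pq}$ and
$$k=\lfloor(c-\mu)\sqrt p\rfloor,\qquad\ell=\lceil(c+2\mu)\sqrt p\,\rceil.$$
If $p$ is large in terms of $h$ and $m$, this pair is admissible by
Proposition \ref{pairs}(a).

\item {\it $q$ is a square and $p$ is large.} Here $h\ge4$, so $c_1=c-1$ lies
strictly between $0$ and $1$. Fix $\mu>0$ with $c_1+2\mu<1$ and
$c_1+2\mu<\frac m{m-1}(c_1-\mu)$. Take $Q=p\sqrt q$ and
$$k=p+\lfloor(c_1-\mu)p\rfloor,\qquad\ell=p+\lceil(c_1+2\mu)p\rceil.$$
If $p$ is large in terms of $h$ and $m$, this pair is admissible by
Proposition \ref{pairs}(b).

\item {\it $p$ is one of the finitely many remaining primes.} Put $\tau=1$ if
$q$ is a square, and $\tau=\sqrt p$ otherwise. As $(q,h)$ is not exceptional,
$c\tau$ is irrational. It therefore has infinitely many non-zero digits in
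base $p$. Choose $j\ge0$ so that $k=\lfloor p^jc\tau\rfloor$ has at least $m$
non-zero digits. By Lucas' theorem and Proposition \ref{pairs}(c), the pair
$(k,\ell)=(k,k+1)$ is admissible. With $Q=p^j\tau\sqrt q$ we have
$$k\sigma<c<\ell\sigma\le4.$$
The numbers $k\sigma$ and $\ell\sigma$ depend only on $h$, $m$, $p$ and
$\tau$. So one $\mu>0$ serves for all these cases.
\end{itemize}
This proves the claim, and with it Theorem \ref{main}. $\square$

\subsection{Large characteristic}

For odd powers of a large prime, Proposition \ref{pairs}(a) gives explicit
constants.

\begin{thm}\label{explicit}
If $q$ is not a square, then for all integers $g\ge2$ and $m\ge2$,
$$N_q(g)\le2g\sqrt q\,\Bigl(\sqrt{1-\frac1m}+\frac{3m^3}{\sqrt p}\Bigr)
+10\,q\,g^{1/m}.$$
\end{thm}

\noindent
Proof: Put $c=\sqrt{1-1/m}$ and $u=m^3/\sqrt p$. If $u\ge1/8$, then
$c+3u>1$ and the bound follows from (W). So assume $u<1/8$; in particular
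$\sqrt p>64$. Take
$$Q=\sqrt{pq},\qquad k=\lfloor c\sqrt p\rfloor,\qquad
\ell=\lfloor k/c^2\rfloor.$$
Then $k\ge m-1$, so $k<\ell\le2\sqrt p<p\le Q$, and $(k,\ell)$ is admissible
by Proposition \ref{pairs}(a). Take $K=1$ and $w_1=k/Q\le c/\sqrt q$.

If (\ref{weights}) fails, then $N<\kappa qw_1\le2cg\sqrt q$ and we are done.
Otherwise we multiply the inequality of Lemma \ref{basic} by $Q/\ell$. Since
$m^3w_1\le u$ and $w_1Q/\ell\le1$, we get
$$(1-u)N\le(Q/\ell+m)(\kappa+T)+qT.$$
We have $\ell\ge\sqrt p/c-3\ge(1-3u/8)\sqrt p/c$ and $m\le u\sqrt q/4$. Hence
$$Q/\ell+m\le(c+3u/4)\sqrt q\le(1-u)(c+2u)\sqrt q.$$
It follows that
$$N\le2(c+2u)g\sqrt q+\Bigl(\frac54\sqrt q+\frac87q\Bigr)T,$$
and the last term is less than $10\,q\,g^{1/m}$. $\square$

\vspace{10pt}
Since the bound is uniform in $m$, it applies to genera within a logarithm of
$\sqrt p$.

\begin{cor}
If $p$ is a large prime and $g\ge100\sqrt p\,\log p$, then
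$$N_p(g)\le\Bigl(2-\frac1{2\log p}\Bigr)g\sqrt p.$$
\end{cor}

\noindent
Proof: Take $m=\lceil\log p\rceil$. Then $10\,p\,g^{1/m}\le28\max(p,g)$, so
$$N_p(g)\le(2-1/m)g\sqrt p+28p+(6m^3+28)g.$$
The second term is at most $0.28\,g\sqrt p/\log p$, and the third is
$o(g\sqrt p/\log p)$. $\square$

\begin{thm}\label{higher}
Let $h\ge3$, $m\ge2$ and $0<\theta<\pi/h$, and suppose that
$$(m-1)\sin h\theta<\sin((h-2)\theta).$$
There is a constant $M$ such that $N_q(g)<g\sqrt q/\cos\theta$ whenever $q$
is not a square, $p\ge M$, and $g^{1-1/m}\ge Mq^{(h-2)/2}$.
\end{thm}

\noindent
Proof: The hypotheses give
$R(\theta)<2\cos\theta<\frac m{m-1}R(\theta)$. Fix $0<\mu<1$ with
$2\cos\theta+\mu<\frac m{m-1}R(\theta)$. Take $Q=\sqrt{pq}$ and
$$k=\lfloor R(\theta)\sqrt p\rfloor,\qquad
\ell=\lceil(2\cos\theta+\mu)\sqrt p\,\rceil.$$
For large $p$ this pair is admissible by Proposition \ref{pairs}(a), and
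Lemma \ref{asymptotic} applies. $\square$

\begin{exa}
{\rm Let $p\to\infty$ with $g\sim p^\alpha$. Theorem \ref{higher} gives the
following bounds for $\limsup N_p(g)/(g\sqrt p)$.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
range & $(h,m)$ & from (O) & from Theorem \ref{higher}\\
\hline
$3/5<\alpha<1$ & $(3,6)$ & $2$ & $\sqrt{10/3}=1.825\ldots$\\
$2/3<\alpha<1$ & $(3,4)$ & $2$ & $\sqrt3=1.732\ldots$\\
$3/4<\alpha<1$ & $(3,3)$ & $2$ & $\sqrt{8/3}=1.632\ldots$\\
$5/4<\alpha<3/2$ & $(4,5)$ & $\sqrt2$ & $4/3=1.333\ldots$\\
$4/3<\alpha<3/2$ & $(4,4)$ & $\sqrt2$ & $\sqrt{12/7}=1.309\ldots$\\
\hline
\end{tabular}
\end{center}}
\end{exa}

\end{document}
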